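\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{geometry}

\def\dbar{\bar\partial}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\A{{\mathbb A}}
\def\PP{{\mathbb P}}
\def\Ok{{\mathcal O}}
\def\J{{\mathcal J}}
\def\W{{\mathcal W}}
\def\Jac{{\mathcal J}ac}
\def\p{{\mathfrak p}}
\def\q{{\mathfrak q}}
\def\m{{\mathfrak m}}
\newcommand{\gf}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\adj}{adj}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{A Jacobian socle formula for arbitrary systems of equations}
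\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given any $m$ holomorphic functions, we prove that the quotient of the ideal they generate by their Jacobian ideal is the radical ideal of the components of codimension $m$ of their zero set. This removes the homological hypothesis from theorems of Vasconcelos and L\"ark\"ang. Our main result is the same formula for polynomials over an arbitrary regular domain, including mixed characteristic, with no assumption of flatness or finiteness.

One application is a Nullstellensatz over the integers which, after multiplication by the Jacobian, has a linear degree bound and no denominators. The formula also contains the Lipman-Sathaye Jacobian theorem, the basic form of the Brian\c{c}on-Skoda theorem and the direct summand theorem. In positive characteristic it characterizes splinters.
\end{abstract}

\maketitle

\section{Introduction}

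The Jacobian determinant connects residues with ideal membership. For a complete intersection it converts the residue into the fundamental cycle, and by duality it therefore detects which functions vanish on the zero set. This argument breaks down when the equations have components of excess dimension, or when they depend on parameters in a way that is not flat. In this article we show that its conclusion nevertheless holds in both situations.

\subsection{The socle formula}

Let $\Ok=\Ok_{\C^n,0}$, and let $f=(f_1,\dots,f_m)$ be a tuple in $\Ok$, where $1\le m\le n$. We write $\J(f)$ for the ideal it generates, $Z(f)$ for its zero set, and $\Jac(f)$ for the ideal of $m\times m$ minors of its Jacobian matrix. Let $\J_m(f)$ consist of the functions that vanish on each irreducible component of $Z(f)$ of codimension $m$.

Suppose that $f$ is a complete intersection. The Coleff-Herrera product $\mu^f$ has annihilator $\J(f)$, \cite{DS,Pa}, and $\mu^f\wedge df_1\wedge\dots\wedge df_m$ is $(2\pi i)^m$ times the current of integration on $Z(f)$, counted with multiplicities, \cite{CH}. Hence
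\begin{equation}\label{eq:socle}
\J(f):\Jac(f)=\J_m(f).
\end{equation}
When $m=n$, this says that the Jacobian determinant generates the socle of $\Ok/\J(f)$. Scheja and Storch, \cite{SS}, proved this statement at an isolated zero over any field in which the multiplicity of the zero is nonzero.

For $m=n$, the formula \eqref{eq:socle} holds for every tuple, by results of Wiebe, \cite{Wi}, Vasconcelos, \cite{Va}, and Hickel, \cite{Hi}. For $m<n$, Vasconcelos proved it for polynomials over a field under a homological hypothesis. L\"ark\"ang, \cite[Theorem~1.4]{La}, derived it from his comparison formula for residue currents, provided that $\Ok/\J(f)$ has projective dimension at most $m$. This is a serious restriction, since already three functions can give arbitrarily large projective dimension, \cite{Bru}. Our first result is that no hypothesis is needed.

\begin{thm}\label{thm:analytic}
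The formula \eqref{eq:socle} holds for every tuple $f=(f_1,\dots,f_m)$ in $\Ok$. In particular, $\Jac(f)\subseteq\J(f)$ precisely when all components of $Z(f)$ have codimension less than $m$.
\end{thm}

This gives a closed formula for the radical of any ideal, see Corollary~\ref{cor:radical}.

\subsection{A socle formula over regular rings}

Let now $S$ be a Noetherian domain with fraction field $K$, and let $f=(f_1,\dots,f_m)$ be polynomials in $S[x]=S[x_1,\dots,x_n]$, of degrees $d_1,\dots,d_m$. We define the ideals $\J(f)$ and $\Jac(f)$ of $S[x]$ as before, differentiating with respect to $x$. Let $Z(f)$ be the zero scheme of $f$ over the algebraic closure $\bar K$. A \emph{top component} is an irreducible component of $Z(f)$ of codimension $m$ whose multiplicity is nonzero in $K$. The last condition is automatic in characteristic zero. We let $\J_m(f)\subseteq S[x]$ be the ideal of polynomials vanishing on all top components.

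The following is our main result.

\begin{thm}\label{thm:main}
Let $S$ be a regular domain, and let $f=(f_1,\dots,f_m)$ be any tuple in $S[x_1,\dots,x_n]$. Then
\[
\J(f):\Jac(f)=\J_m(f).
\]
Moreover, if $h\in\J_m(f)$ and $\Delta$ is an $m\times m$ minor of the Jacobian matrix, then there are $q_j\in S[x]$ such that
\begin{equation}\label{eq:division}
h\Delta=\sum_{j=1}^m q_jf_j,\qquad \deg (q_jf_j)\le \deg h+\sum_{i=1}^m(d_i-1).
\end{equation}
\end{thm}

Note that the condition on $h$ only concerns the generic fibre, while the conclusion holds over $S$. Thus the ideal generated by $\Delta$ in $S[x]/\J(f)$ is always torsion-free over $S$, and $\Delta$ annihilates both the $S$-torsion and the nilradical of this algebra. The closest earlier relative statements that we know, \cite{SS} and \cite[Th\'eor\`eme~3.1]{Hi}, concern complete intersections which are finite and projective over $S$.

\subsection{A Nullstellensatz with a linear degree bound}

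If $f_1,\dots,f_n\in\Z[x_1,\dots,x_n]$ have degree at most $d$ and no common complex zero, then $\sum q_jf_j$ is a nonzero integer for suitable $q_j\in\Z[x]$. In general the $q_j$ must have degree of order $d^n$, and the integer cannot be taken to be $1$, see \cite{Bro,BY}. By Theorem~\ref{thm:main}, both difficulties disappear when the integer is replaced by the Jacobian.

\begin{cor}\label{cor:null}
Let $f_1,\dots,f_n\in\Z[x_1,\dots,x_n]$ have degree at most $d$ and Jacobian determinant $\Delta$. A polynomial $h\in\Z[x]$ vanishes at all isolated zeros of $f$ in $\C^n$ if and only if
\[
h\Delta=\sum q_jf_j\quad\text{with } q_j\in\Z[x] \text{ and } \deg(q_jf_j)\le\deg h+n(d-1).
\]
\end{cor}

Nothing is assumed about non-isolated zeros, zeros at infinity, or reductions modulo primes. See Example~\ref{ex:mp} for an illustration.

\subsection{Singular base rings and the direct summand theorem}

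A Noetherian domain $S$ is a \emph{splinter} if it is a direct summand, as a module, of each finite extension ring. It is a \emph{derived splinter} if $S\to R\Gamma(Y,\Ok_Y)$ has a left inverse in the derived category for each proper surjective morphism $Y\to\Spec S$. Hochster's direct summand conjecture, \cite{Ho1}, proved by Andr\'e, \cite{Andr}, says that regular rings are splinters. Bhatt proved that they are derived splinters, \cite[Theorem~1.2]{Bh2}. For complex varieties, derived splinters are the same as rational singularities, \cite{Ko,Bh1}.

\begin{thm}\label{thm:splinter}
Let $S$ be a Noetherian domain, and consider systems with $m=n$ and Jacobian determinant $\Delta$.
\begin{enumerate}
\item[(a)] If $S$ is a derived splinter, then \eqref{eq:division} has a solution whenever $h$ vanishes on $Z(f)$. If in addition all maximal ideals of $S$ have positive residue characteristic, then it has a solution whenever $h\in\J_m(f)$.
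\item[(b)] Assume that $\Delta\in\J(f)$ for every $m$ and every system of $m$ homogeneous polynomials in $m$ variables with a nontrivial zero over $\bar K$. Then $S$ is a splinter.
\end{enumerate}
\end{thm}

A system as in (b) has no isolated zeros, so the hypothesis there is a special case of \eqref{eq:socle}. In characteristic $p>0$, splinters are derived splinters, \cite[Theorem~1.4]{Bh1}. Hence \emph{a Noetherian domain of positive characteristic is a splinter if and only if the socle formula holds for all square systems over it}.

Part (b) also shows that Theorem~\ref{thm:main} contains the direct summand theorem. This is not a new proof of that theorem, since we use \cite{Bh2}, but it explains why an input of such depth is required. In Section~\ref{sect:appl} we similarly obtain the theorems of Lipman-Sathaye and Brian\c{c}on-Skoda by choosing particular systems.

\subsection{Methods and related work}

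In \cite{La} the Koszul complex of $f$ is compared with a free resolution of $\Ok/\J(f)$. We compare it instead with the structure sheaves of the varieties that arise when the equations are imposed one at a time, as in the intersection algorithm of St\"uckrad and Vogel, \cite{SV}. This identifies the Jacobian with the class of a cycle of codimension $m$. It then remains to show that the part of the cycle lying in the excess components contributes nothing.

For holomorphic functions, this follows from Grauert-Riemenschneider vanishing. Over a ring, we use the divisibility of Jacobians of curves, an idea taken from Suslin's rigidity theorem, \cite{Su}. This vanishing is close in spirit to the vanishing of maps of Tor studied by Ma, \cite{Ma}. The device of tensoring a Koszul complex with $R\Gamma(Y,\Ok_Y)$, and descending by a derived splitting, comes from the work of Ma, McDonald, R.G.\ and Schwede on the Brian\c{c}on-Skoda theorem, \cite{MMRS}.

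Over $\C$, the weaker inclusion $\sqrt{\J(f)}\,\Jac(f)\subseteq\J(f)$ can already be extracted from the proof of \cite[Lemma~8.3]{An}. See also \cite{ELSV} for the relation between Jacobian minors and multiplier ideals. Unlike Theorem~\ref{thm:analytic}, this inclusion requires $h$ to vanish on the excess components too.

\section{Currents, cycles and algebraic residues}

In this section we fix notation and recall the facts about residues that we need.

\subsection{Currents with values in the Koszul complex}\label{ssect:koszul}

Let $f$ be a tuple in $\Ok$. We consider germs of currents with values in the exterior algebra on $e_1,\dots,e_m$, where the $e_j$ anticommute with forms of odd degree. Let $\delta_f$ be contraction with $f$, and put $\nabla=\delta_f-\dbar$. We write $T\sim T'$ if $T-T'$ is $\nabla$-exact. This relation is preserved under multiplication by holomorphic forms.

If $\omega$ is a holomorphic form and $\omega\sim0$, then the coefficients of $\omega$ belong to $\J(f)$. Indeed, by solving a finite sequence of $\dbar$-equations, one modifies a solution of $\nabla v=\omega$ to a holomorphic solution of $\delta_fv=\omega$, see \cite{An}.

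\subsection{The cycles associated to a tuple}\label{ssect:cycles}

If $W$ is an irreducible variety and $u$ is a function, we let $u\cdot W$ be the divisor of $u$ on $W$ when $u|_W\not\equiv0$, and we put $u\cdot W=0$ otherwise. This operation extends linearly to cycles. Let $\gamma_0$ be the ambient space, and define
\begin{equation}\label{eq:gamma}
\gamma_{k}=f_{k}\cdot\gamma_{k-1},\qquad k=1,\dots,m.
\end{equation}
Then $\gamma_k$ is an effective cycle of codimension $k$, supported in $Z(f_1,\dots,f_k)$. We use the same definitions for homogeneous polynomials on projective space.

Near a point where $f$ is a complete intersection, no component is discarded, and $\gamma_k$ is the cycle of the scheme $Z(f_1,\dots,f_k)$, by \cite[Lemma~1.7.2]{Fu}. In particular, an isolated zero of a square system occurs in $\gamma_m$ with its usual multiplicity.

\subsection{The Cousin complex}

Let $R$ be a regular ring. For a prime $\p$ of height $k$, put $E(\p)=H^k_\p(R_\p)$. If $g=(g_1,\dots,g_k)$ is a system of parameters of $R_\p$, then the submodule of $E(\p)$ annihilated by $g$ is isomorphic to $R_\p/(g)$. We write $\gf{a}{g}$ for the element corresponding to $a$. These symbols obey the transformation law
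\begin{equation}\label{eq:trans}
\gf{a}{g}=\gf{a\det A}{g'}\quad\text{if } g'=gA.
\end{equation}

On a regular Noetherian scheme $U$, the sum of the modules $E(\eta)$ over the points $\eta$ of codimension $k$ forms the $k$th term of an injective resolution $\mathcal C^\bullet$ of $\Ok_U$, the Cousin complex, see \cite[Chapters IV and V]{Ha}. Its differential $\partial$ is the connecting map in local cohomology. With a suitable sign in each degree, it has the following description. Let $(R,\m)$ be regular local of dimension $k+1$, let $(g_1,\dots,g_k,s)$ be a system of parameters, and let $a\in R$. Then
\begin{equation}\label{eq:cousin}
\partial\sum_{\p}\gf{a/s}{g}_\p=\gf{a}{g,s},
\end{equation}
where $\p$ runs through the minimal primes of $(g)$.

\subsection{The fundamental class of a prime}\label{ssect:class}

Let $d:R\to\Omega$ be any derivation into a free module of finite rank, and put $\Omega^k=\bigwedge^k\Omega$. If $t=(t_1,\dots,t_k)$ generates $\p R_\p$, we define
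\[
c_\p=\gf{dt_1\wedge\dots\wedge dt_k}{t}\in E(\p)\otimes\Omega^k.
\]
By \eqref{eq:trans}, this does not depend on $t$. It is the algebraic counterpart of the integration current, cf.\ \cite{EZ}. From the definition,
\begin{equation}\label{eq:ann}
uc_\p=0\quad\text{and}\quad c_\p\wedge du=0\qquad\text{for } u\in\p,
\end{equation}
and
\begin{equation}\label{eq:zero}
c_\p=0\quad\text{if $dt=0$ for some } t\in\p R_\p\setminus\p^2R_\p.
\end{equation}

\section{The socle formula for holomorphic functions}

In this section $f$ is an arbitrary tuple in $\Ok$, and all varieties and currents are germs at the origin. The argument serves as a model for the proof of Theorem~\ref{thm:main}. For a cycle $\gamma$ of codimension $k$, put $T_\gamma=[\gamma]\wedge e_k\wedge\dots\wedge e_1$.

\begin{prop}\label{prop:plan}
With $\gamma_k$ as in \eqref{eq:gamma}, we have $df_k\wedge\dots\wedge df_1\sim(-2\pi i)^kT_{\gamma_k}$.
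\end{prop}

\begin{proof}
By induction, it suffices to show that
\[
df_{k+1}\wedge T_W\sim-2\pi i\,T_{f_{k+1}\cdot W}
\]
for each component $W$ of $\gamma_k$. If $f_{k+1}$ vanishes on $W$, then both sides are zero. Otherwise $df_{k+1}/f_{k+1}$ is locally integrable on $W$, and we put
\[
v=e_{k+1}\wedge\frac{df_{k+1}}{f_{k+1}}\wedge T_W.
\]
Since $f_1,\dots,f_k$ vanish on $W$, we have $\delta_fv=df_{k+1}\wedge T_W$. The Poincar\'e-Lelong formula on $W$ gives $\dbar v=-2\pi i\,T_{f_{k+1}\cdot W}$. Thus the two sides differ by $\nabla v$.
\end{proof}

\begin{lma}\label{lma:gr}
Let $V\subseteq Z(f)$ be irreducible of codimension $m$, and assume that $V$ is not a component of $Z(f)$. Then $\omega\wedge T_V\sim0$ for every holomorphic $(n-m)$-form $\omega$.
\end{lma}

\begin{proof}
Choose an irreducible $W$ of codimension $m-1$ with $V\subset W\subseteq Z(f)$, and a projective resolution of singularities $\pi:\widetilde W\to W$. Some component $D$ of $\pi^{-1}(V)$ maps onto $V$. For dimension reasons, $D$ is a divisor and $D\to V$ is generically finite, say of degree $r>0$.

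The current $\pi^*\omega\wedge[D]$ is $\dbar$-closed of bidegree $(\dim W,1)$. By the Grauert-Riemenschneider theorem, \cite{GR,Ta}, the first direct image under $\pi$ of the canonical sheaf of $\widetilde W$ is zero. Hence $\pi^*\omega\wedge[D]=\dbar\tilde u$ for a current $\tilde u$ near $\pi^{-1}(0)$. The current $u=\pi_*\tilde u/r$ on $(\C^n,0)$ satisfies $\dbar u=\omega\wedge[V]$, and $f_ju=0$ since $\pi^*f_j=0$. Therefore $\nabla(u\wedge e_m\wedge\dots\wedge e_1)=-\omega\wedge T_V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
Put $df=df_m\wedge\dots\wedge df_1$. Let $h\in\J_m(f)$, and let $\omega$ be a holomorphic $(n-m)$-form. If a component $V$ of $\gamma_m$ is a component of $Z(f)$, then $hT_V=0$. If it is not, then $h\omega\wedge T_V\sim0$ by Lemma~\ref{lma:gr}. Proposition~\ref{prop:plan} now gives $h\omega\wedge df\sim0$. Letting $\omega$ run through the forms $dz_I$, we get $h\Jac(f)\subseteq\J(f)$ from Section~\ref{ssect:koszul}.

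The other inclusion is obtained as in \cite{La}. Near a general point of a component of codimension $m$, the tuple $f$ is a complete intersection. If $h\Jac(f)\subseteq\J(f)$, then $h\mu^f\wedge df=0$ there, so $h$ vanishes on the component.
\end{proof}

\begin{cor}\label{cor:radical}
Let $\J\subset\Ok$ be a nonzero proper ideal. Let $g$ consist of $m$ general linear combinations of generators of $\J$, and put $P_m=\J(g):\Jac(g)$. Then $P_m:(P_m:\J)$ is the ideal of the components of $Z(\J)$ of codimension $m$. Consequently,
\[
\sqrt{\J}=\bigcap_{m=1}^n P_m:(P_m:\J).
\]
\end{cor}

\begin{proof}
For general $g$, the set $Z(g)\setminus Z(\J)$ is empty or of pure codimension $m$. The components of $Z(\J)$ of codimension $m$ are therefore exactly those components of $Z(g)$ of codimension $m$ that lie in $Z(\J)$. Since $P_m=\J_m(g)$, the double quotient selects these components.
\end{proof}

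\section{A Poincar\'e-Lelong formula over a base}\label{sect:pl}

In this section we prove an analogue of Proposition~\ref{prop:plan} for families. The point is to obtain an identity over the whole base, and not only on the generic fibre.

\subsection{The local formula}

For smooth varieties over a field, the next lemma belongs to the classical theory of the fundamental class, cf.\ \cite{EZ}. We give a proof, since we need it for arbitrary derivations and in mixed characteristic. We write $\ell$ for length.

\begin{lma}\label{lma:local}
Let $(R,\m)$ be an excellent regular local ring of dimension $k+1$, with a derivation as in Section~\ref{ssect:class}. If $\p$ has height $k$ and $u\in R\setminus\p$, then
\[
\partial c_\p=0\quad\text{and}\quad\partial\Big(c_\p\wedge\frac{du}{u}\Big)=\ell\big(R/(\p,u)\big)\,c_\m.
\]
\end{lma}

\begin{proof}
Let $\bar B$ be the normalization of $B=R/\p$. We use induction on the finite number $\ell(\bar B/B)$, for all $R$ and $k$ simultaneously.

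If $B=\bar B$, then $\p=(t_1,\dots,t_k)$ and $\m=(t_1,\dots,t_k,s)$. Modulo $\p$, we have $u=\varepsilon s^e$, where $\varepsilon$ is a unit and $e=\ell(B/uB)$. By \eqref{eq:ann},
\[
c_\p\wedge du/u=c_\p\wedge(d\varepsilon/\varepsilon+e\,ds/s),
\]
and both formulas follow from \eqref{eq:cousin}.

Otherwise, adjoin an element of $\bar B\setminus B$ to $B$. This gives a ring $B'=R[z]/\p'$ whose localizations satisfy the induction hypothesis. We extend $d$ to $R[z]$ by adding a basis element $dz$ to $\Omega$, and we descend from $R[z]$ to $R$ by taking residues in $z$.

Let $\q$ be a prime of $R$, and let $\q'$ run through the primes of $R[z]$ over $\q$ whose residue field $\kappa(\q')$ is finite over $\kappa(\q)$. Then $\bigoplus E(\q')$ is the union of the modules $R_\q[z]/(G,g)$, where $G$ is monic and $g$ is a system of parameters of $R_\q$. Let $\tau_G(a)$ be the coefficient of $z^{-1}$ in the expansion of $a/G$ at infinity, and define
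\[
\Res:\bigoplus E(\q')\to E(\q),\qquad \Res\gf{a}{G,g}=\gf{\tau_G(a)}{g}.
\]
This is well defined by \eqref{eq:trans}, since $\tau_{GG_1}(aG_1)=\tau_G(a)$. We extend $\Res$ to form-valued elements by first contracting with $\partial/\partial z$.

If $t$ generates $\q R_\q$, then $\q'R_\q[z]=(G,t)$ for a monic $G$ of degree $[\kappa(\q'):\kappa(\q)]$. Since $\tau_G(\partial G/\partial z)=\deg G$, we get
\begin{equation}\label{eq:resc}
\Res c_{\q'}=[\kappa(\q'):\kappa(\q)]\,c_\q.
\end{equation}

We claim also that for $\beta\in E(\p')$,
\begin{equation}\label{eq:resd}
\partial\Res\beta=\sum_{\m'}\Res\partial_{\m'}\beta,
\end{equation}
where $\m'$ runs through the maximal ideals containing $\p'$, and $\partial_{\m'}$ is the differential of $R[z]_{\m'}$. Choose a monic $G\in\p'$ and a regular sequence $g$ of length $k$ in $\p$, both annihilating $\beta$. The ring $D'=R[z]/(G,g)$ is finite and free over $D=R/(g)$. Inverting the nonzerodivisors of $D$ thus turns $D'$ into the product of its localizations at its minimal primes. Hence there are $a\in R[z]$ and $s\in\m$, with $s$ a nonzerodivisor on $D$, such that $a/s$ represents $\beta$ in the factor of $\p'$ and is zero in all other factors. Then $\tau_G(a)/s$ represents $\Res\beta$ at $\p$, and is zero at the other minimal primes of $D$. By \eqref{eq:cousin}, the two sides of \eqref{eq:resd} are
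\[
\gf{\tau_G(a)}{g,s}\quad\text{and}\quad\Res\gf{a}{G,g,s},
\]
and these agree by definition.

Since $\kappa(\p')=\kappa(\p)$, we have $\Res c_{\p'}=c_\p$. By \eqref{eq:resc}, \eqref{eq:resd} and induction, $\partial c_\p=0$ and
\[
\partial\Big(c_\p\wedge\frac{du}{u}\Big)=\sum_{\m'}\ell(B'_{\m'}/uB'_{\m'})\,[\kappa(\m'):\kappa(\m)]\,c_\m=\ell_B(B'/uB')\,c_\m.
\]
Finally, $\ell_B(B'/uB')=\ell(B/uB)$, because $B'/B$ has finite length.
\end{proof}

\subsection{Fundamental classes of families}

Let $Y$ be a normal integral scheme of finite type over $\Z$, with function field $L$. Let $X=\A^{m+1}_Y$, with coordinates $x_0,\dots,x_m$. We let $\Omega$ be the free $\Ok_X$-module on $dx_1,\dots,dx_m$, and we put
\[
du=\sum_{j=1}^m\frac{\partial u}{\partial x_j}\,dx_j.
\]
Thus $d$ annihilates $\Ok_Y$ and $x_0$.

For an integral subvariety $W\subseteq\PP^m_L$ of codimension $k$, let $\W$ be the reduced closure in $X$ of the affine cone over $W$. Let $c_W$ be the fundamental class of the generic point of $\W$. We call $W$ \emph{admissible} if all fibres of $\W\to Y$ have dimension at most $m+1-k$. A cycle is admissible if its components are.

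\begin{lma}\label{lma:family}
Let $W$ be admissible of codimension $k$. Then $c_W$ defines a class in $\Ext^k_X(\Ok_\W,\Omega^k)$.

Assume further that $k<m$, that $u\in\Gamma(Y,\Ok_Y)[x_0,\dots,x_m]$ is homogeneous and does not vanish on $W$, and that $u\cdot W=\sum\nu_VV$ is admissible. Let $\delta$ be the connecting map of
\[
0\to\Ok_\W\xrightarrow{u}\Ok_\W\to\Ok_\W/(u)\to0.
\]
Then, with a sign depending only on $k$,
\begin{equation}\label{eq:family}
\delta(c_W\wedge du)=\pm\sum\nu_Vc_V\quad\text{in }\Ext^{k+1}_X(\Ok_\W/(u),\Omega^{k+1}),
\end{equation}
where $c_V$ is pulled back along $\Ok_\W/(u)\to\Ok_{\mathcal V}$.
\end{lma}

\begin{proof}
Let $U\subseteq X$ be the inverse image of the regular locus of $Y$. If $\eta\in\W\setminus U$ lies over $y\in Y$, then normality and admissibility give
\[
\depth\Ok_{X,\eta}=\depth\Ok_{Y,y}+\dim\Ok_{X_y,\eta}\ge2+k.
\]
So the local cohomology sheaves of $\Ok_X$ along $\W\setminus U$ vanish in degrees at most $k+1$. It follows that for each coherent sheaf $\mathcal M$ supported in $\W$, the restriction
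\[
\Ext^i_X(\mathcal M,\Omega^j)\to\Ext^i_U(\mathcal M,\Omega^j)
\]
is bijective for $i=k$ and injective for $i=k+1$. We may therefore work on $U$, and compute with its Cousin complex.

By \eqref{eq:ann} and Lemma~\ref{lma:local}, $c_W$ is a cocycle of degree $k$ in $\Hom_U(\Ok_\W,\mathcal C^\bullet\otimes\Omega^k)$. This proves the first statement. By the same lemma, $\delta(c_W\wedge du)$ is represented, up to sign, by
\[
\partial\Big(c_W\wedge\frac{du}{u}\Big)=\sum_\eta\ell\big(\Ok_{\W,\eta}/(u)\big)\,c_\eta,
\]
where $\eta$ runs through the points of $\W\cap U$ of codimension $k+1$ in $U$. The points in the generic fibre give $\sum\nu_Vc_V$. If $\eta$ lies over a non-generic point $y$, then, as $X\to Y$ is smooth, a regular parameter of $\Ok_{Y,y}$ is also a regular parameter of $\Ok_{X,\eta}$. Thus $c_\eta=0$ by \eqref{eq:zero}.
\end{proof}

\subsection{Comparison with the Koszul complex}

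Let $F_1,\dots,F_m\in\Gamma(Y,\Ok_Y)[x_0,\dots,x_m]$ be homogeneous, and let $\gamma_k$ be the associated cycles \eqref{eq:gamma} on $\PP^m_L$. Let $\mathcal K_k$ be the Koszul complex of $F_1,\dots,F_k$ on $X$, placed in degrees $-k,\dots,0$.

A global section $\omega$ of $\Omega^j$ defines a map on the term of degree $-k$, and so a class $[\omega]\in\Ext^k_X(\mathcal K_k,\Omega^j)$. If $W\subseteq Z(F_1,\dots,F_k)$ is admissible of codimension $k$, we let
\[
\langle W\rangle\in\Ext^k_X(\mathcal K_k,\Omega^k)
\]
be the pullback of $c_W$ along the augmentation $\mathcal K_k\to\Ok_\W$. We extend this notation linearly to cycles.

\begin{prop}\label{prop:plalg}
\begin{enumerate}
\item[(a)] If $\gamma_1,\dots,\gamma_m$ are admissible, then
\[
[dF_1\wedge\dots\wedge dF_m]=\pm\langle\gamma_m\rangle.
\]
\item[(b)] Let $C\subseteq Z(F)$ be an integral curve, and let $u$ be a homogeneous polynomial over $\Gamma(Y,\Ok_Y)$ not vanishing on $C$. If $C$ and $u\cdot C$ are admissible, then $\langle u\cdot C\rangle=0$.
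\item[(c)] Let $\zeta\in Z(F)$ be an admissible point. Then $\langle\zeta\rangle$ is annihilated by every homogeneous polynomial vanishing at $\zeta$. If $\zeta\in\{x_0=0\}$, then $\langle\zeta\rangle=0$.
\end{enumerate}
\end{prop}

\begin{proof}
We show by induction that $[dF_1\wedge\dots\wedge dF_k]=\pm\langle\gamma_k\rangle$. For $k=0$ both classes equal $1$. The complex $\mathcal K_{k+1}$ is the cone of multiplication by $F_{k+1}$ on $\mathcal K_k$. The connecting map
\[
\delta:\Ext^k_X(\mathcal K_k,\Omega^{k+1})\to\Ext^{k+1}_X(\mathcal K_{k+1},\Omega^{k+1})
\]
takes $[\omega]$ to $\pm[\omega]$. It therefore suffices to prove, for each component $W$ of $\gamma_k$ and with a sign depending only on $k$, that
\[
\delta(\langle W\rangle\wedge dF_{k+1})=\pm\langle F_{k+1}\cdot W\rangle.
\]
If $F_{k+1}$ vanishes on $W$, then both sides are zero by \eqref{eq:ann}. Otherwise the augmentations form a morphism from the triangle $\mathcal K_k\to\mathcal K_k\to\mathcal K_{k+1}$ to the triangle $\Ok_\W\to\Ok_\W\to\Ok_\W/(F_{k+1})$, and the identity is the pullback of \eqref{eq:family}. This proves (a).

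In (b), the augmentation $\mathcal K_m\to\Ok_{\mathcal V}$ of each component $V$ of $u\cdot C$ factors through $\Ok_\W\to\Ok_\W/(u)$, where $W=C$. By \eqref{eq:family}, the class $\sum\nu_Vc_V$ lies in the image of the connecting map. By exactness, it is then zero already in $\Ext^m_X(\Ok_\W,\Omega^m)$.

Part (c) follows from \eqref{eq:ann} and from \eqref{eq:zero} with $t=x_0$.
\end{proof}

\section{The socle formula for polynomials}

In this section we prove Theorem~\ref{thm:splinter}(a) and Theorem~\ref{thm:main}. If some $f_j$ is constant, then $\Jac(f)=0$ and there are no top components, so there is nothing to prove. We thus assume that all $d_j\ge1$.

Until the last step we also assume that $m=n$. Let $F_j$ and $H$ be the homogenizations of $f_j$ and $h$, and put
\[
\Delta_F=\det(\partial F_i/\partial x_j)_{1\le i,j\le m},\qquad\rho=\deg h+\sum(d_j-1).
\]
Let $M$ be the part of degree $\rho$ of $S[x_0,\dots,x_m]/\J(F)$. It is a finitely generated $S$-module, and \eqref{eq:division} has a solution if and only if $H\Delta_F$ is zero in $M$.

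By the theorem of Scheja and Storch, $\Delta$ is nonzero in the local ring of $Z(f)$ at a top component. Hence, over any domain $S$,
\begin{equation}\label{eq:easy}
h\Delta\in\J(f)K[x]\quad\Longrightarrow\quad h\in\J_m(f).
\end{equation}

\subsection{Divisibility of the excess part}

The next result replaces Lemma~\ref{lma:gr}. Let $\mathcal K^\vee$ be the dual of the Koszul complex of $F$ over $S[x_0,\dots,x_m]$, so that $H^m(\mathcal K^\vee)=S[x_0,\dots,x_m]/\J(F)$.

\begin{prop}\label{prop:div}
Let $S$ be a Noetherian domain, let $h\in\J_m(f)$, and let $N\ge1$ be an integer. There is a proper surjective morphism $Y\to\Spec S$ such that the image of $H\Delta_F$ in
\begin{equation}\label{eq:group}
H^m\big(\mathcal K^\vee\otimes^{\mathbf L}_SR\Gamma(Y,\Ok_Y)\big)
\end{equation}
is divisible by $N$. If $h$ vanishes on $Z(f)$, then $Y$ can be chosen so that the image is zero.
\end{prop}

\begin{proof}
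The hypotheses are unchanged if $S$ is replaced by the subring generated by the coefficients of $f$ and $h$, and the conclusion is preserved by base change. So we may assume that $S$ is finitely generated over $\Z$.

Form the cycles $\gamma_k$ of $F$ on $\PP^m_{\bar K}$. Let $\zeta$ be a point of $\gamma_m$ which is a non-isolated point of $Z(f)\subseteq\A^m_{\bar K}$. It lies on an integral projective curve $C\subseteq Z(F)$, and $C$ meets $\{x_0=0\}$ in some point $\zeta_\infty$. Lift $\zeta$ and $\zeta_\infty$ to the normalization of $C$. The group of divisor classes of degree zero on this smooth projective curve is the group of $\bar K$-points of an abelian variety, and so it is divisible, in any characteristic. Pushing forward to $C$, we get
\begin{equation}\label{eq:move}
\zeta=\zeta_\infty+N\alpha+u\cdot C-v\cdot C,
\end{equation}
where $\alpha$ is a zero-cycle on $C$, and $u,v$ are homogeneous polynomials not vanishing on $C$. We fix such a relation for each of the finitely many points $\zeta$.

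Only finitely many subvarieties have occurred: the components of the $\gamma_k$, the curves $C$, and the points of the cycles in \eqref{eq:move}. Choose a finite extension $L$ of $K$ over which all of them, and all the $u$ and $v$, are defined. The subvarieties are geometrically integral over $L$, so \eqref{eq:gamma} and \eqref{eq:move} hold over $L$ with the same multiplicities. The integral closure $S'$ of $S$ in $L$ is finite over $S$, and after scaling, $u$ and $v$ have coefficients in $S'$.

Each of the subvarieties gives an $L$-point of a Hilbert scheme of $\PP^m$ with fixed Hilbert polynomial, and these schemes are projective over $S'$. Let $Y$ be the normalization of the closure of the resulting $L$-point of their product. Then $Y$ has function field $L$, and is proper and surjective over $\Spec S$. Each of our subvarieties $W$ extends to a flat family in $\PP^m_Y$. The cone over this family contains $\W$, so $W$ is admissible.

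We can now apply Proposition~\ref{prop:plalg}. The form $dx_1\wedge\dots\wedge dx_m$ identifies \eqref{eq:group} with $\Ext^m_X(\mathcal K_m,\Omega^m)$. By part (a), the image of $H\Delta_F$ is $\pm H\langle\gamma_m\rangle$. There are three kinds of points $\zeta$ in $\gamma_m$.

If $\zeta$ lies at infinity, then $\langle\zeta\rangle=0$ by part (c). If $\zeta$ is an isolated point of $Z(f)$, then its coefficient is its multiplicity $\mu$, see Section~\ref{ssect:cycles}. Since $h\in\J_m(f)$, either $\mu=0$ in $S$ or $H(\zeta)=0$, so $\mu H\langle\zeta\rangle=0$. Finally, if $\zeta$ is a non-isolated point of $Z(f)$, then \eqref{eq:move} and parts (b) and (c) give $\langle\zeta\rangle=N\langle\alpha\rangle$.

Thus $H\langle\gamma_m\rangle$ is divisible by $N$. If $h$ vanishes on $Z(f)$, then $H\langle\zeta\rangle=0$ for the points of the third kind as well.
\end{proof}

\subsection{Descent to the base ring}

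\begin{proof}[Proof of Theorem~\ref{thm:splinter}(a)]
A left inverse of $S\to R\Gamma(Y,\Ok_Y)$ induces an additive left inverse of the map from $H^m(\mathcal K^\vee)$ to \eqref{eq:group}. If $h$ vanishes on $Z(f)$, then Proposition~\ref{prop:div} gives $H\Delta_F\in\J(F)$.

If $h\in\J_m(f)$, we get that $H\Delta_F$ is divisible by every $N\geq 1$ modulo $\J(F)$. Taking the part of degree $\rho$, we see that its class lies in $\bigcap_NNM$. By the Krull intersection theorem, this class vanishes in the localization of $M$ at each maximal ideal containing a prime number. If all maximal ideals are of this kind, the class is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume first that $m=n$. In view of \eqref{eq:easy}, we must show that $H\Delta_F=0$ in $M$ when $h\in\J_m(f)$. Regular rings are derived splinters, \cite[Theorem~1.2]{Bh2}, so Theorem~\ref{thm:splinter}(a) settles two cases: $S$ is finitely generated over $\Z$, or $S$ is local of positive residue characteristic. Since the claim is local on $S$, it remains to treat a regular local ring containing $\Q$.

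The coefficients of $f$ and $h$ lie in a finitely generated subring of $K$, which becomes regular after one nonzero element is inverted. By the first case above, there is an identity
\begin{equation}\label{eq:generic}
sh\Delta=\sum r_jf_j,\qquad s\in S\setminus\{0\},\quad r_j\in S[x].
\end{equation}
By Popescu's theorem, \cite{Po}, a regular $\Q$-algebra is a filtered colimit of smooth $\Z$-algebras. Hence $s,h,f,r$ and the identity \eqref{eq:generic} lift, with the same degrees, along a homomorphism $S_1\to S$, where $S_1$ is smooth over $\Z$. Passing to a connected component, we may assume that $S_1$ is a domain. The lift of $s$ is nonzero, so by \eqref{eq:easy} the lift of $h$ vanishes on the top components of the lift of $f$. The first case gives \eqref{eq:division} over $S_1$, and we map this identity to $S$.

Let now $m\le n$ be arbitrary, and let $\Delta$ be the minor with respect to the variables $x_i$, $i\in I$. We regard the homogenization $F$ as a square system in these variables, over the regular ring $S[x_0,x_i:i\notin I]$. Its Jacobian determinant $\Delta_F$ is homogeneous of degree $\sum(d_j-1)$ in $x_0,\dots,x_n$, and equals $\Delta$ when $x_0=1$.

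The isolated geometric zeros of this square system are the points lying over the generic points of the cones over those components $V$ of $Z(f)$ of codimension $m$ for which the projection $V\to\A^{n-m}$ to the remaining variables is dominant. The multiplicity of such a zero is the multiplicity of $V$ times the inseparable degree of the projection. Thus, if $h\in\J_m(f)$, then $H$ vanishes on the top components of the square system, and $H\Delta_F\in\J(F)$. Taking homogeneous parts and setting $x_0=1$ gives \eqref{eq:division}.

Conversely, suppose that $h\Jac(f)\subseteq\J(f)$, and let $V$ be a top component. Choose $I$ so that the projection is \'etale at some smooth point of $V$. Then $V$ gives top components of the square system. Since $x_0^rH\Delta_F\in\J(F)$ for some $r$, it follows from \eqref{eq:easy} that $h$ vanishes on $V$.
\end{proof}

\begin{ex}\label{ex:mp}
For $n,d\ge2$, consider the system of Masser and Philippon,
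\[
x_1^d,\quad x_1-x_2^d,\quad\dots,\quad x_{n-2}-x_{n-1}^d,\quad1-x_{n-1}x_n^{d-1}.
\]
It has no zeros, and every identity $1=\sum q_jf_j$ has $\deg q_1\ge d^n-d^{n-1}$, see \cite{Bro}. Its Jacobian is an integer multiple of
\[
x_1^{d-1}\cdots x_{n-2}^{d-1}x_{n-1}^{d}x_n^{d-2}.
\]
Replacing $x_{n-1}^d$ by $x_{n-2}$, then $x_{n-2}^d$ by $x_{n-3}$, and so on, one arrives at a multiple of $x_1^d$ without exceeding degree $n(d-1)$. This is the identity that Corollary~\ref{cor:null} predicts for $h=1$.
\end{ex}

\section{Direct summands and integral closures}\label{sect:appl}

In this section we apply the socle formula to three particular systems. The first one gives the converse part of Theorem~\ref{thm:splinter}.

\begin{proof}[Proof of Theorem~\ref{thm:splinter}(b)]
Let $B\subseteq\bar K$ be a finite extension of $S$, and let $\mathfrak b=(b_1,\dots,b_r)$ be an ideal of $S$. We show that $\mathfrak bB\cap S=\mathfrak b$. Suppose that $0\neq a\in S$ and $a=\sum b_i\beta_i$ with $\beta_i\in B$.

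For each large $d$, there are monic polynomials over $S$ of degree $d$ with roots $\beta_1,\dots,\beta_r$, respectively. Let $G_i(y_0,y_i)$ be their homogenizations. The system
\[
f=\Big(ay_0-\sum b_iy_i,\ G_1,\ \dots,\ G_r\Big)
\]
in the variables $y_0,\dots,y_r$ has the zero $(1,\beta_1,\dots,\beta_r)$. Hence $\Delta\in\J(f)$. Modulo $\mathfrak b$ and $y_0$, this reads
\[
d^ra\,(y_1\cdots y_r)^{d-1}\in(y_1^d,\dots,y_r^d)\subseteq(S/\mathfrak b)[y_1,\dots,y_r].
\]
So $d^ra\in\mathfrak b$. The same holds with $d+1$ in place of $d$, and therefore $a\in\mathfrak b$.

Every finite extension ring of $S$ has a quotient which is a domain containing $S$, so ideals of $S$ are contracted from all finite extensions. Applied to principal ideals, this shows that $S$ is normal. Over a normal Noetherian domain, an extension from which all ideals are contracted is pure, \cite{Ho2}, and a pure finite extension splits.
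\end{proof}

Linear systems give a Brian\c{c}on-Skoda theorem for matrices.

\begin{cor}
Let the domain $S$ be a derived splinter, let $A$ be an $m\times m$ matrix over $S$, and let $b\in S^m$. If $\det A$ is integral over the ideal generated by the entries of $\adj(A)b$, then $\det A\in(b_1,\dots,b_m)$.
\end{cor}

\begin{proof}
We may assume that $\det A\ne0$. The only zero of $f=Ax-b$ is then $\zeta=\adj(A)b/\det A$. Dividing an equation of integral dependence by its leading term, we obtain $h\in S[x]$ with $h(\zeta)=0$ and $h(0)=1$. By Theorem~\ref{thm:splinter}(a), $h\det A\in\J(f)$. Now set $x=0$.
\end{proof}

If $A$ is $a$ times the identity, this says that $a^m\in(b_1,\dots,b_m)$ whenever $a$ is integral over $(b_1,\dots,b_m)$. This is the basic form of the Brian\c{c}on-Skoda theorem, \cite{BS,LS,MMRS}.

Our last corollary is, for regular $S$, the Jacobian theorem of Lipman and Sathaye, \cite{LS}.

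\begin{cor}
Let the domain $S$ be a derived splinter, and let $B=S[x_1,\dots,x_m]/P$ be a domain containing $S$, with normalization $\bar B$. If $f_1,\dots,f_m\in P$ have Jacobian determinant $\Delta$, then $\Delta\bar B\subseteq B$.
\end{cor}

\begin{proof}
We may assume that $\Delta\notin P$. By the Jacobian criterion, $K[x]/\J(f)$ is then the product of the fraction field of $B$ and another ring. Given $\beta\in\bar B$, write the element $(\beta,0)$ of this product as $a/s$, with $a\in S[x]$ and $0\neq s\in S$.

Lift an integral equation for $\beta$ to $S[x][y]$ and multiply it by $y$. This gives $h=y^r+h_1y^{r-1}+\cdots$, with $r\ge2$, which vanishes at all zeros of the system $(f,sy-a)$. The Jacobian of this system is $s\Delta$. By Theorem~\ref{thm:splinter}(a), after reduction modulo $P$,
\[
s\Delta h=(sy-s\beta)q\quad\text{for some } q\in B[y].
\]
Thus $q=\Delta h/(y-\beta)$, whose coefficient of $y^{r-2}$ is $\Delta(\beta+h_1)$. It follows that $\Delta\beta\in B$.
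\end{proof}

\end{document}
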